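# Periods of Abelian Sheaves Beyond the Uniformizable Locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abelian sheaves and Anderson's $A$-motives are function field counterparts of abelian varieties. For the uniformizable ones, the analogue of the Hodge conjecture is a theorem of Pink and Hartl–Juschka, and the analogue of Grothendieck's period conjecture is a theorem of Papanikolas. In this article we remove the hypothesis of uniformizability. We first show that in general there is no Betti realization in vector spaces. We construct a substitute which exists for every $A$-motive over a global function field, at every place and for every type of reduction, and which comes with a period matrix. For this realization we prove the Hodge conjecture for pure $A$-motives. We also prove that for every abelian sheaf, and more generally for every mixed $A$-motive, the transcendence degree of the periods equals the dimension of the motivic Galois group.

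## Introduction

The period matrix of a complex abelian variety compares its singular cohomology with its de Rham cohomology. Two conjectures describe the information contained in this matrix. The Hodge conjecture says which of the resulting linear structures have an algebraic origin. Grothendieck's period conjecture says that, over a number field, the periods generate a field whose transcendence degree is the dimension of the motivic Galois group.

Let $C$ be a curve over $\mathbb F_q$ with function field $Q$, and let $A$ be the ring of functions regular outside a point $\infty$. The role of abelian varieties is then played by Anderson's $A$-motives [An] and by Hartl's abelian sheaves [Ha], which are pure $A$-motives with additional data at $\infty$. In this setting both conjectures have been proved, the first by Pink [P1] and Hartl–Juschka [HJ], the second by Papanikolas [Pa]. However, both theorems concern only *uniformizable* motives. For the others the period lattice has too small a rank, and there is no full period matrix to begin with.

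This restriction is serious once the dimension exceeds one. Hartl's uniformization of the moduli stacks of abelian sheaves covers the formal neighborhood of a single isogeny class in the fiber at $\infty$, which is in general a proper closed subset. An abelian sheaf whose reduction lies outside this subset is not uniformizable; see also [BH]. Our aim is to give all abelian sheaves a Hodge theory and a theory of periods.

One cannot do this with $Q$-vector spaces. In Section 2 we exhibit a pure motive of generic characteristic whose endomorphisms rule out any such realization, as in Serre's argument for supersingular elliptic curves. So the target category has to change.

Let $L$ be a function field in one variable over $k=\overline{\mathbb F}_q$, and let $M$ be an $A$-motive over $L$ whose characteristic is a non-constant point $\theta\in C(L)$. Fix any place $w$ of $L$ and a uniformizer $\pi\in L$. A *limit module* is a Frobenius module over $k(C)[\pi^{-1}]$ which is an iterated extension of Frobenius modules over $k(C)$. Its definition does not involve $\theta$.

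**Comparison Theorem 4.2.** *After adjoining a root of $\pi$, there are a limit module $B(M)$ and a Frobenius equivariant map $\Psi_M\colon B(M)\to M$ which is rigid analytic outside finitely many points of $C(k)$ and generically an isomorphism. They are unique up to unique isomorphism and compatible with exact sequences and tensor products.*

The value of $\sigma^*\Psi_M$ at $\theta$ is an invertible matrix $\Pi_M$, which we call the *period matrix*. If $w$ lies above $\infty$, $M$ is uniformizable and $L$ is large enough, then $B(M)$ is trivial and $\Pi_M$ is the usual period matrix. The order of vanishing of $\Psi_M$ at $\theta$ assigns a Hodge–Pink degree $h(B')$ to each subobject $B'$ of $B(M)$.

**Hodge Theorem 5.2.** *Let $M$ be pure of weight $\mu$. Then $h(B')\le\mu\cdot\operatorname{rk}B'$ for every subobject $B'\subset B(M)$. Equality holds if and only if $B'$ comes from a submotive of $M$ over the completion of $L$.*

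**Period Theorem 6.1.** *Let $M$ be mixed, for example the motive of an abelian sheaf, and let $G_M$ be its motivic Galois group. Then at every place $w$*
$$\operatorname{trdeg}_L L(\Pi_M)=\dim G_M .$$

The theorem in the text also gives an exact formula for motives which are not mixed. As an illustration we prove the algebraic independence of the four periods of an explicit non-uniformizable abelian sheaf.

For bad reduction the pair $(B(M),\Psi_M)$ is constructed using $\pi$, like the Hyodo–Kato isomorphism [HyK], and the theorems hold for every choice of $\pi$. Moreover $\Psi_M$ can then have essential singularities at points where $M$ has no singularity at all (Example 6.4). These points resemble the degenerators in the compactification of the stacks of shtukas [Lf].

We close by describing what we take from earlier work.

- Our only Diophantine input is the linear independence criterion of Anderson–Brownawell–Papanikolas [ABP]. The passage from linear to algebraic relations follows [Pa].
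- For good reduction, $\Psi_M$ is the familiar lift of the identity by iteration of Frobenius; see [Ha, §8], [GL], [HK]. Chang–Wei–Yu [CWY] proved the algebraic independence of the resulting periods at finite places for Carlitz motives with complex multiplication. We use their device of making a finite place infinite by restriction of scalars. A different notion of $v$-adic period is studied in [Ma].
- Proposition 3.5 is a birational version of Gardeyn's semistability theorem [Ga], and it parallels the triangularization of Mahler equations by Roques [Ro]. The normal form by polar parts is modeled on the Katz–Gabber extension [Ka].
- Analytic Frobenius modules on open parts of $C$ are the points of Li-Huerta's stack [LH]. The constant ones correspond to Kottwitz's global set.
- The proof of the Hodge conjecture in [HJ] covers mixed uniformizable motives and rests on the classification in [HP]. We treat only pure motives, and use a direct growth estimate.

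## Table of Contents

**Part One. Motives**
1. $A$-Motives and Their Galois Groups
2. An Obstruction

**Part Two. The Limit Realization**

3. Limit Modules
4. The Comparison Isomorphism
5. The Hodge Theorem

**Part Three. Periods**

6. The Period Theorem
7. Proof of the Period Theorem

A. Background on Tannakian Categories

## Notation

Unadorned tensor products of rings are taken over $\mathbb F_q$. We use the following symbols.

| Symbol | Meaning |
|---|---|
| $k$ | an algebraic closure of $\mathbb F_q$, of characteristic $p$ |
| $C$, $\infty$ | a smooth projective geometrically irreducible curve over $\mathbb F_q$ and a rational point on it |
| $A$, $Q$, $\breve Q$ | $\Gamma(C\smallsetminus\infty,\mathcal O_C)$, its fraction field, and $k\otimes Q=k(C)$ |
| $L$, $\theta$ | a function field in one variable over $k$ and a point of $C(L)\smallsetminus C(k)$ |
| $w$, $\pi$, $K$ | a place of $L/k$, a uniformizer $\pi\in L$, and the completion $K=k((\pi))$ |
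| $\bar\theta$ | the reduction of $\theta$ at $w$, a point of $C(k)$ |
| $\mathbb C$, $\bar L$ | a completed algebraic closure of $K$ and the algebraic closure of $L$ in it |
| $R\subset E\subset\mathcal E$ | the rings $\breve Q[\pi^{-1}]\subset L(C)\subset\breve Q((\pi))$ |

The endomorphism $\sigma$ is the identity on $Q$ and the $q$-th power map on $k$, $L$, $K$ and $\mathbb C$. In particular $\sigma(\pi)=\pi^q$. For $x\in C(\mathbb C)$ and $i\in\mathbb Z$ we obtain $x^{(i)}$ by raising the coordinates of $x$ to the power $q^i$. The points $\theta^{(i)}$ are pairwise distinct.

The letter $S$ denotes a finite set of closed points of $C$ which contains $\infty$ and the point below $\bar\theta$. We put $A_S=\Gamma(C\smallsetminus S,\mathcal O_C)$ and choose $s\in Q$ whose set of poles is $S$. Then $A_S$ is finite and free over $\mathbb F_q[s]$, and $|s(\theta)|>1$. The ring of rigid analytic functions on $(C\smallsetminus S)_K$ is
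$$\mathcal O_S=A_S\otimes_{\mathbb F_q[s]}K\{\!\{s\}\!\},$$
where $K\{\!\{s\}\!\}$ is the ring of entire power series. Since $K\{\!\{s\}\!\}\subset k[s]((\pi))$, expansion in powers of $\pi$ embeds $\mathcal O_S$ into $\mathcal E$. This is compatible with enlarging $S$.

# Part One. Motives

## 1. $A$-Motives and Their Galois Groups

**Definition 1.1.** An *$A$-motive* over $L$ is a finite projective $L\otimes A$-module $M$ with an injective homomorphism $\tau\colon\sigma^*M\to M$ whose cokernel is supported at $\theta$. Its *dimension* is $\dim_L\operatorname{coker}\tau$. In the same way one defines $A_S$-motives, and motives over extensions of $L$.

A *$\tau$-module* over one of the fields $\breve Q$, $E$, $\mathcal E$ is a finite dimensional vector space $V$ with an isomorphism $\tau\colon\sigma^*V\to V$. We also view $\tau$ as a semilinear map, given in a basis by $y\mapsto\Phi\,\sigma(y)$. Each of the three fields has $Q$ as its field of $\sigma$-invariants. So the $\tau$-modules over it form a Tannakian category over $Q$, and forgetting $\tau$ is a fiber functor. Subobjects are the $\tau$-stable subspaces.

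**Definition 1.2.** For a $\tau$-module $V$ over $E$, let $\langle V\rangle$ be the Tannakian subcategory generated by $V$. Let $G_V\subset \mathrm{GL}(V)$ be the automorphism group scheme of the forgetful functor on $\langle V\rangle$. For an $A$-motive $M$ we apply this to its generic fiber $M_E$ and write $\langle M\rangle$ and $G_M$. We call $G_M$ the *motivic Galois group*.

The dimension of $G_M$ does not depend on the fiber functor. The subobjects of $M_E$ correspond to the saturated $\tau$-stable submodules of $M$, which we call *submotives*.

Let $x$ be a closed point of $C$ with uniformizer $z\in Q$. Completing a $\tau$-module over $E$ or $\breve Q$ at $x$ gives an isocrystal. We call the negatives of its Dieudonné–Manin slopes [La, Appendix B] the *weights at $x$*. Thus $\tau=z^{-\lambda}\sigma$ has weight $\lambda$. Weights are unchanged by extension of the base field, and they behave in the usual way for subquotients, duals and tensor products.

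If all weights at $x$ equal an integer $\lambda$, there is a basis in which $z^\lambda\Phi$ is regular at the points above $x$. Indeed, the iterates of a lattice under $z^\lambda\tau$ stay bounded and therefore generate a stable lattice.

An $A$-motive has only the weight $0$ at each $x\ne\infty$. It is *pure* if it has a single weight $\mu$ at $\infty$. Since the divisor of $\det\tau$ has degree zero, we then have
$$\dim M=\mu\cdot\operatorname{rk}M. \tag{1.1}$$
The restriction of an abelian sheaf to $C\smallsetminus\infty$ is pure [Ha, §2]. We call $M$ *mixed* if every composition factor of $M_E$ has a single weight at $\infty$. This includes the mixed motives of [HJ].

The next lemma is used only in the examples.

**Lemma 1.3.** *Suppose that $M$ is defined over a global field $L_0$ with $kL_0=L$, and let $v\neq\infty$ be a place of $Q$. Then the Zariski closure of the image of $\operatorname{Gal}(L_0^{\rm sep}/L_0)$ on the $v$-adic realization $V_v(M)$ has dimension at most $\dim G_M$.*

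*Proof.* Every object of $\langle M\rangle$ has a lattice at $v$ on which $\tau$ is an isomorphism. Hence $V_v$ is a fiber functor on $\langle M\rangle$. Its automorphism group is the stabilizer of finitely many subspaces $V_v(N)$, where the $N$ are subobjects of tensor constructions on $M$. These $N$ are defined over a finite extension of $L_0$. So the automorphism group contains the image of an open subgroup of the Galois group. ∎

## 2. An Obstruction

**Proposition 2.1.** *Let $A=\mathbb F_q[t]$. There is a pure $A$-motive $M$ of rank $4$ and dimension $2$ such that $\langle M\rangle$ has no fiber functor over $Q_\infty$, and hence none over $Q$.*

*Proof.* Write $t=x+x^{-1}$, and let $L=k(\xi)$ with $\theta=\xi+\xi^{-1}$. Put
$$M=L[x,x^{-1}]^{2},\qquad \tau=(x-\xi)\,P\,\sigma,\qquad P=\begin{pmatrix}0&x^{-1}\\1&0\end{pmatrix},$$
where $\sigma(x)=x$. This is an $A$-motive of rank $4$ and dimension $2$. We have $\tau^2=(x-\xi)(x-\xi^q)x^{-1}\sigma^2$. The factor has simple poles at $x=0$ and $x=\infty$, the two points above $t=\infty$. So $M$ is pure of weight $1/2$.

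The matrices $P$ and $\operatorname{diag}(a,a^q)$ for $a\in\mathbb F_{q^2}$ commute with $\tau$. They generate the quaternion algebra $D$ over $\mathbb F_q(x)$ which is ramified at $x=0$ and $x=\infty$. Thus $D\otimes_QQ_\infty$ is a product of two quaternion division algebras over $Q_\infty$, and its faithful modules have dimension at least $8$. A fiber functor over $Q_\infty$ would produce a faithful module of dimension $4$. ∎

# Part Two. The Limit Realization

## 3. Limit Modules

**Definition 3.1.** A *limit module* is a finite free $R$-module with a semilinear map $\tau$ whose matrix in some basis is block upper triangular, with diagonal blocks that are invertible matrices over $\breve Q$. A module is *constant* if it is the base change of a $\tau$-module over $\breve Q$. A $\tau$-module over $\mathcal E$ is *semistable* if it is an iterated extension of constant ones.

Tensor products and duals of limit modules are limit modules.

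**Lemma 3.2.** *Base change from $R$ to $\mathcal E$ is an equivalence between limit modules and semistable $\tau$-modules.*

*Proof.* Let $B$ be a limit module. We claim that $1-\tau$ is bijective on $B\otimes_R(\mathcal E/R)$. Using the filtration we may assume $B=N\otimes_{\breve Q}R$. Then the module in question is $N\otimes_{\breve Q}\pi\breve Q[[\pi]]$, and the inverse is $\sum_{j\ge0}\tau^j$.

By the snake lemma, $1-\tau$ has the same kernel and the same cokernel on $B$ and on $B_{\mathcal E}$. Apply this to $B=\operatorname{Hom}(B'',B')$ for two limit modules $B'$ and $B''$. The kernel is the group of morphisms $B''\to B'$, and the cokernel classifies the extensions of $B''$ by $B'$. Full faithfulness follows. Essential surjectivity follows by induction on the rank. ∎

**Lemma 3.3.** *A simple $\tau$-module $N$ over $\breve Q$ remains simple over $\mathcal E$.*

*Proof.* Let $W\neq0$ be a subobject of $N_{\mathcal E}$. The reduction of $W\cap N[[\pi]]$ modulo $\pi$ is a $\tau$-stable subspace of $N$ of dimension $\dim W$. So it is all of $N$. ∎

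**Corollary 3.4.** *The base changes of limit modules to $E$ form a Tannakian subcategory $\mathcal L$ of the $\tau$-modules over $E$, closed under subquotients. Base change identifies limit modules with objects of $\mathcal L$, and these with semistable $\tau$-modules over $\mathcal E$.*

*Proof.* Full faithfulness follows from Lemma 3.2 and the inclusions $R\subset E\subset\mathcal E$. By Lemma 3.3, a $\tau$-module over $\mathcal E$ is semistable if and only if its composition factors are constant. So semistability passes to subquotients.

Let $V\in\mathcal L$ and let $U\subset V$ be a subobject. Then $U_{\mathcal E}\cong U'_{\mathcal E}$ for some $U'\in\mathcal L$. The inclusion of $U'_{\mathcal E}$ into $V_{\mathcal E}$ is defined over $E$, so it identifies $U'$ with $U$. Quotients are treated by duality. ∎

**Proposition 3.5.** *Every $\tau$-module $V$ over $\mathcal E$ becomes semistable over $\breve Q((\pi^{1/n}))$ for some $n$ prime to $p$.*

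*Proof.* By induction on $m=\dim V$ we may assume that $V$ is simple. It then suffices to find a non-zero constant subobject after such an extension.

Choose $e\ne0$ in the dual of $V$. Then $e,\tau e,\dots,\tau^{m-1}e$ is a basis of the dual, and so is its image under $\tau$. Hence $e=\sum_{i=1}^mb_i\tau^ie$ with $b_i\in\mathcal E$. Replacing $e$ by $\pi^\rho e$ replaces $b_i$ by $\pi^{\rho(1-q^i)}b_i$. We take
$$\rho=\min_i\frac{\operatorname{ord}_\pi b_i}{q^i-1},$$
adjoin the required root of $\pi$, and rename it $\pi$. Now all $b_i$ are integral and at least one is a unit.

Use the coordinates $y_j=\langle y,\tau^je\rangle$ on $V$, for $0\le j<m$. Then
$$(\tau y)_0=\sum_{i=1}^m b_i\,\sigma(y_{i-1}),\qquad (\tau y)_j=\sigma(y_{j-1})\quad(j\geq1).$$
So the lattice $\Lambda$ of vectors with integral coordinates is $\tau$-stable. Let $i$ be the largest index for which $b_i$ is a unit. The first $i$ coordinates define a quotient of $\bar\Lambda=\Lambda/\pi\Lambda$ on which $\tau$ is bijective. Since $\sigma$ is bijective on $\breve Q$, the subspace $N=\bigcap_j\tau^j\bar\Lambda$ is therefore non-zero, and $\tau$ is bijective on it.

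Choose a $\breve Q$-linear lift $\iota\colon N\to\Lambda$ and put $\iota_j=\tau^j\iota\,\tau^{-j}$. The difference $\iota_{j+1}-\iota_j$ takes values in $\tau^j(\pi\Lambda)\subset\pi^{q^j}\Lambda$. So the $\iota_j$ converge to a $\breve Q$-linear lift which commutes with $\tau$. The induced map $N_{\mathcal E}\to V$ is injective, because the map of lattices is injective modulo $\pi$. ∎

## 4. The Comparison Isomorphism

We first show that formal solutions converge.

**Lemma 4.1.** *Let $N$ be an $A_S$-motive over $K$, and let $y\in N_{\mathcal E}$ satisfy $\tau y=y$.*

1. *After enlarging $S$ we have $y\in N\otimes_{K\otimes A_S}\mathcal O_S$.*
2. *If $y\ne0$, then $y$ has the same order at all points $\theta^{(i)}$ with $i\geq0$, and $\sigma^*y$ does not vanish at $\theta$.*

*Proof.* 1. Write $N$ as a direct summand of a free module and extend $\tau$ by zero. Then $y=\Theta\,\sigma(y)$ with $\Theta=\sum_{i\ge-c}\Theta_i\pi^i$. The $\Theta_i$ are matrices over $k\otimes A_S$ whose poles have order at most some constant $c'$. For $y=\sum y_j\pi^j$ we obtain
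$$y_j=\sum_{i+qj'=j}\Theta_i\,\sigma(y_{j'}).$$
Only indices $j'\le(j+c)/q$ occur, and they are smaller than $j$ once $j>c/(q-1)$.

Enlarge $S$ so that the finitely many non-zero $y_j$ with $j\le c/(q-1)$ are regular outside $S$. Then all $y_j$ are. Let $\delta(j)$ be the largest pole order among the $y_i$ with $i\le j$. The recursion gives $\delta(j)\le\delta((j+c)/q)+c'$, and hence $\delta(j)=O(\log j)$. So $\sum y_j\pi^j$ converges on every affinoid $\{|s|\le\rho\}$.

2. We have $y=\tau(\sigma^*y)$, and $\tau$ is an isomorphism outside $\theta$. Therefore $y$ has the same order at $x$ and at $x^{(1)}$ unless $x^{(1)}=\theta$. This proves the first assertion. It also shows that the orders at the points $\theta^{(i)}$ with $i<0$ are all equal. These infinitely many points lie in the affinoid $\{|s|\le|s(\theta)|\}$, so the common order is zero. Finally, the order of $\sigma^*y$ at $\theta$ is the order of $y$ at $\theta^{(-1)}$. ∎

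**Comparison Theorem 4.2.** *Let $M$ be an $A$-motive over $L$. After replacing $(L,\pi)$ by $(L(\pi^{1/n}),\pi^{1/n})$ for some $n$ prime to $p$, the following holds.*

1. *For every $N\in\langle M\rangle$ there are a limit module $B(N)$ and an isomorphism of $\tau$-modules $\Psi_N\colon B(N)_{\mathcal E}\to N_{\mathcal E}$. The pair is unique up to unique isomorphism.*
2. *The functor $N\mapsto B(N)_E$ is an exact tensor functor $\langle M\rangle\to\mathcal L$, and $\Psi$ is an isomorphism of tensor functors.*
3. *For large $S$ the map $\Psi_M$ is defined over $\mathcal O_S$, and $\sigma^*\Psi_M$ is invertible at $\theta$.*

*Proof.* By Proposition 3.5 we may assume that $M_{\mathcal E}$ is semistable. Then so is $N_{\mathcal E}$ for all $N\in\langle M\rangle$, and Corollary 3.4 gives 1 and 2.

For large $S$ the matrix of $B=B(M)$ is invertible over $(k\otimes A_S)[\pi^{-1}]\subset L\otimes A_S$. So $B$ defines an $A_S$-motive on which $\tau$ is an isomorphism, and $B^\vee\otimes M$ is an $A_S$-motive as well. Apply Lemma 4.1 to the invariant elements $\Psi_M$ and $\det\Psi_M$. ∎

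From now on we assume that this extension of $L$ has been made.

**Definition 4.3.** The *period isomorphism* of $M$ at $w$ is
$$(\sigma^*\Psi_M)(\theta)\colon\ \sigma^*B(M)|_\theta\otimes_LK\ \xrightarrow{\ \sim\ }\ H_{\rm dR}(M)\otimes_LK,\qquad H_{\rm dR}(M)=\sigma^*M|_\theta .$$
Its matrix with respect to $L$-bases of the two fibers is the *period matrix* $\Pi_M$. The field $L(\Pi_M)$ does not depend on the bases.

**Remark 4.4.** Suppose that $M$ has good reduction, in the sense that $\tau$ has a matrix $\Phi\in \mathrm{GL}_r(\breve Q[[\pi]])$. Let $\Phi_0$ be its reduction. Then $B(M)$ is the constant module with matrix $\Phi_0$, and
$$\Psi_M=\lim_{n\to\infty}\ \Phi\,\sigma(\Phi)\cdots\sigma^n(\Phi)\,\bigl(\Phi_0\,\sigma(\Phi_0)\cdots\sigma^n(\Phi_0)\bigr)^{-1}. \tag{4.1}$$
This does not depend on $\pi$.

Suppose instead that $\bar\theta=\infty$ and that $M$ is uniformizable. Anderson's rigid analytic trivialization is defined over a finite extension of $K$ by [ABP, Proposition 3.1.3]. So after a finite extension of $L$ the module $B(M)$ is trivial, $\Psi_M$ is Anderson's trivialization, and $\Pi_M$ is the usual period matrix.

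## 5. The Hodge Theorem

Following Pink, we call the preimage under $\Psi_M$ of the completion of $M_K$ at $\theta$ the *Hodge–Pink lattice* $\mathfrak q_M$. The degree of the lattice which it induces on a subobject can be described as follows.

**Definition 5.1.** Let $B'\subset B(M)$ be a subobject of rank $n$ in the category of limit modules. The rank one limit module $\wedge^nB'$ has a generator $b$, which is unique up to $R^\times=\breve Q^\times$. The *Hodge–Pink degree* $h(B')$ is the order of vanishing at $\theta$ of the analytic section $\Psi(b)$ of $\wedge^nM$.

**Hodge Theorem 5.2.** *Let $M$ be pure of weight $\mu$ and let $B'\subset B(M)$ be a subobject. Then $h(B')\le\mu\cdot\operatorname{rk}B'$. Equality holds if and only if $\Psi_M(B'_{\mathcal E})=M'_{\mathcal E}$ for a submotive $M'$ of $M_K$.*

*Proof.* Suppose first that $M'$ exists. Then $y=\Psi(b)$ is a section of $\det M'$, and $\tau(\sigma^*y)=uy$ for some $u\in\breve Q^\times$. By Lemma 4.1, applied to $u^{-1}\tau$, the section $\sigma^*y$ does not vanish at $\theta$. So $h(B')=\dim M'$. This equals $\mu\cdot\operatorname{rk}B'$ by (1.1).

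Now let $B'$ be arbitrary of rank $n\ge 1$. Choose $\ell\ge1$ such that $\lambda=\ell n\mu$ is an integer, and put
$$N=(\wedge^nM)^{\otimes\ell},\qquad y=\Psi(b)^{\otimes\ell},\qquad h=\ell\,h(B').$$
Then $N$ is pure of weight $\lambda$, and $\tau y=uy$ with $u\in\breve Q^\times$. Choose $S$ so that $u$ is a unit outside $S$ and $y$ is defined over $\mathcal O_S$. By Lemma 4.1, $y$ vanishes to order $h$ at every $\theta^{(i)}$ with $i\geq0$.

For $P\in C(k)$ above $S$ and for $x\in S$ we set, with Kronecker's $\delta$,
$$a_P=\operatorname{ord}_Pu+\lambda\,\delta_{P,\infty}-h\,\delta_{P,\bar\theta},\qquad a_x=\sum_{P\mid x}a_P .$$
Since the divisor of $u$ has degree zero,
$$\sum_{x\in S}a_x=\lambda-h. \tag{5.1}$$

*Claim. We have $a_x\ge0$ for every $x\in S$. If $a_x=0$, then the ratios of the coordinates of $y$ are meromorphic at the points above $x$.*

Let $z\in Q$ be a uniformizer at $x$. It is a coordinate on the residue disc of each $P\mid x$. Choose an $E$-basis of $N_E$ in which the matrix $\Theta$ of $\tau$ is regular above $x$ if $x\ne\infty$, and has a pole of order at most $\lambda$ if $x=\infty$. The coordinates of $y$ are then Laurent series in $z$ which converge on a small punctured disc around each $P$.

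On the punctured residue disc of $P$ define
$$\omega=\prod_i\Bigl(1-\frac{z(\theta)^{q^i}}{z}\Bigr),$$
where the product runs over those $i\ge0$ for which $\theta^{(i)}$ reduces to $P$. The zeros of $\omega$ are these points $\theta^{(i)}$, and they are simple. So $y'=\omega^{-h}y$ is again analytic on the small punctured discs.

The map $\sigma$ carries Laurent series at $P$ to Laurent series at $P^{(1)}$. We have $\omega=\varepsilon\,\sigma(\omega)$, where $\varepsilon=1-z(\theta)/z$ at $P=\bar\theta$ and $\varepsilon=1$ at all other points. Hence
$$y'=u^{-1}\varepsilon^{-h}\,\Theta\,\sigma(y'). \tag{5.2}$$

Let $f_P(\rho)$ be the logarithm of the Gauss norm of $y'$ on the circle $|z|=e^{-\rho}$ around $P$. For large $\rho$, equation (5.2) gives
$$f_{P^{(1)}}(q\rho)\le q\,f_P(\rho)+a_{P^{(1)}}\,q\rho+O(1).$$
We sum over $P\mid x$ and write $f=\sum_Pf_P$. This yields
$$\frac{f(q\rho)}{q\rho}\le\frac{f(\rho)}{\rho}+a_x+O(1/\rho).$$
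Along a sequence $\rho_j=q^j\rho_0$ we therefore have
$$f(\rho_j)/\rho_j\le j\,a_x+O(1).$$
On the other hand each $f_P(\rho)/\rho$ is bounded below, because $y'$ has a non-zero Laurent coefficient at $P$. So $a_x\geq0$. If $a_x=0$, then $f_P(\rho_j)=O(\rho_j)$ for every $P\mid x$. This means that the Laurent series of $y'$ has only finitely many negative terms. The claim follows.

By (5.1) we obtain $h\le\lambda$, which is the asserted inequality. If $h=\lambda$, then all $a_x$ vanish. The ratios of the coordinates of $y$ are then meromorphic on the whole projective curve, so they lie in $K(C)$ by GAGA. Among them are the ratios of the Plücker coordinates of $\Psi_M(B'_{\mathcal E})$. Hence this $\tau$-stable subspace is defined over $K(C)$, and its intersection with $M_K$ is the required submotive. ∎

**Corollary 5.3.** *Let $M_1$ and $M_2$ be pure of the same weight. Every morphism $\beta\colon B(M_1)\to B(M_2)$ with $\beta(\mathfrak q_{M_1})\subset\mathfrak q_{M_2}$ is induced by a morphism $M_1\to M_2$ over $K(C)$.*

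*Proof.* The hypothesis says that $\Psi_{M_2}\beta\,\Psi_{M_1}^{-1}$ is regular at $\theta$. So the graph of $\beta$ has the same Hodge–Pink degree as $B(M_1)$. By Theorem 5.2 it comes from a submotive of $(M_1\oplus M_2)_K$. ∎

# Part Three. Periods

## 6. The Period Theorem

Let $G_M^{\rm lim}$ be the quotient of $G_M$ which corresponds to the Tannakian subcategory $\langle M\rangle\cap\mathcal L$.

**Period Theorem 6.1.** *For every $A$-motive $M$ over $L$, every place $w$ and every uniformizer $\pi\in L$ we have*
$$\operatorname{trdeg}_LL(\Pi_M)=\dim G_M-\dim G_M^{\rm lim}.$$
*If $M$ is mixed, and in particular if it comes from an abelian sheaf, then $G_M^{\rm lim}$ is finite and the transcendence degree is $\dim G_M$.*

If $B(M)$ is trivial, then so is every object of $\langle M\rangle\cap\mathcal L$. In view of Remark 4.4, the theorem therefore contains the one of Papanikolas.

**Corollary 6.2.** *Let $M$ be the motive of a Drinfeld $A$-module of rank $r$ over $L$ whose endomorphism ring over $\bar L$ is $A$. Then at every place, of good or bad reduction, the $r^2$ entries of $\Pi_M$ are algebraically independent over $L$.*

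*Proof.* The motive is pure. By Pink [P2] its $v$-adic Galois image is open in $\mathrm{GL}_r(Q_v)$. So $\dim G_M=r^2$ by Lemma 1.3. ∎

For the usual periods at $\infty$ this is due to Chang–Papanikolas [CP].

**Example 6.3.** Let $q$ be odd, $A=\mathbb F_q[t]$, $L=k(\theta)$ and $\pi=\zeta=1/\theta$. Choose $a\in\mathbb F_{q^2}\smallsetminus\mathbb F_q$ and put
$$N=\begin{pmatrix}a&-a^2\\1&-a\end{pmatrix},\qquad N_i=\sigma^i(N),\qquad \Phi=1-\zeta t+tN .$$
Then $N^2=0$, and $\kappa=\operatorname{tr}(NN_1)=-(a-a^q)^2$ lies in $\mathbb F_q^\times$. The matrix $\Phi$ defines the motive $M$ of an abelian sheaf of rank $2$ and dimension $2$ in the family of [Ha, §4].

The motive has good reduction, with $\Phi_0=1+tN$. Consecutive terms in (4.1) differ by $\zeta^{q^n}$ times a matrix over $k[\zeta,t]$ of degree $O(n)$ in $t$. So we may substitute $t=\theta$ and obtain
$$\Pi_M=\lim_{n\to\infty}\ \bigl(1-\theta^{1-q}+\theta N_1\bigr)\cdots\bigl(1-\theta^{1-q^n}+\theta N_n\bigr)\cdot(1-\theta N_n)\cdots(1-\theta N_1).$$

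The matrix $\Phi_0\,\sigma(\Phi_0)$ has trace $2+\kappa t^2$, so it has infinite order. Hence $B(M)$ is not trivial, even after an extension of $L$, and $M$ is not uniformizable. We claim that nevertheless *the four entries of $\Pi_M$ are algebraically independent over $\mathbb F_q(\theta)$*.

For $c\in\{0,1\}$ consider the place $\zeta=c$ of $\mathbb F_{q^2}(\theta)$. For almost all $v$, its geometric Frobenius acts on $V_v(M)$ with eigenvalues $(1-ct)^2\alpha_c^{\pm1}$, where
$$\alpha_c+\alpha_c^{-1}=2+\kappa\,(t^{-1}-c)^{-2}.$$
The field $Q(\alpha_c)$ is obtained by adjoining a square root of $\kappa\bigl(\kappa+4(t^{-1}-c)^2\bigr)$. These are two different quadratic extensions of $Q$. Choose $v$ split in the first and inert in the second.

The Zariski closure of the Galois image in $\mathrm{PGL}_2$ then contains a split and a non-split maximal torus. Its identity component is therefore not solvable, so it is all of $\mathrm{PGL}_2$. The determinant for $c=1$ is $(1-t)^4$, which has infinite order. Hence the Galois image is Zariski dense in $\mathrm{GL}_2$. Lemma 1.3 and Theorem 6.1 prove the claim.

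**Example 6.4.** Replace $N$ by $\theta N$ in the previous example and let $\pi^{q-1}=\zeta$. After multiplying the basis by $\pi$, the matrix of $\tau$ becomes $tN+\zeta-\zeta^2t$. Its reduction $tN$ has rank one. The proof of Proposition 3.5 shows that $B(M)$ has a constant subobject with $\tau=t\,\sigma$. This subobject has a non-zero weight at $t=0$, whereas $M$ has only the weight $0$ there. So $\Psi_M$ has an essential singularity at $t=0$. Thus one cannot avoid enlarging $S$ in Theorem 4.2.

## 7. Proof of the Period Theorem

We first compare the numbers in $\Pi_M$ with the functions in $\Psi_M$. Then we determine the Zariski closure of $\Psi_M$. The first step rests on the following result.

**Theorem 7.1** ([ABP, Theorem 3.1.1 and Proposition 3.1.3]). *Let $\vartheta\in\bar L$ with $|\vartheta|>1$. Let $\Theta$ be an $n\times n$ matrix over $\bar L[s]$ whose determinant vanishes at most at $s=\vartheta$. Let $\psi$ be a column of $n$ power series over $\mathbb C$ which converge for $|s|\le1$ and satisfy $\sigma^{-1}(\psi)=\Theta\psi$. Then $\psi$ is entire. For every row $\rho$ over $\bar L$ with $\rho\,\psi(\vartheta)=0$ there is a row $P$ over $\bar L[s]$ with $P\psi=0$ and $P(\vartheta)=\rho$.*

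To match the setting of [ABP], note that $\bar L$ is an algebraic closure of $\mathbb F_q(\vartheta)$ and that our absolute value induces the infinite place of this field.

In the next two lemmas all functions are viewed in the field of meromorphic functions on the connected curve $(C\smallsetminus S)_{\mathbb C}$.

**Lemma 7.2.** *Let $N$ be an $A_S$-motive over $L$ and let $y$ be a $\tau$-invariant section of $N$ over $\mathcal O_S$. Then the $\bar L$-span of the coordinates of $(\sigma^*y)(\theta)$ and the $\bar L(C)$-span of the coordinates of $y$ have the same dimension.*

*Proof.* We extend the base field to $\bar L$. Then $N$ is finite and free over $\bar L[s]$. Consider the submodules $N_1\subset N_2\subset N_3$ defined as follows.

- $N_1$ is the common kernel of all $\bar L[s]$-linear forms on $N$ that annihilate $y$.
- $N_2=A_S\cdot N_1$.
- $N_3$ is the saturation of $N_2$ in $N$.

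So $N_1$ is the smallest saturated $\bar L[s]$-submodule of which $y$ is an analytic section, and $N_3$ is the smallest saturated $\bar L\otimes A_S$-submodule with this property. The second dimension in the lemma is $\operatorname{rk}N_3$.

Since $y=\tau(\sigma^*y)$, the module $N_1$ lies in the saturation of $\tau(\sigma^*N_1)$. Both have the same rank, so $N_1$ is $\tau$-stable. Hence so are $N_2$ and $N_3$. As $N_3$ is saturated, the determinant of $\tau$ on $N_3$ divides the one on $N$. So the cokernel of $\tau$ on $N_3$ is supported at $\theta$.

We claim that $\sigma^*N_2$ and $\sigma^*N_3$ agree at $\theta$. The module $X=N_3/N_2$ has finite length, and $\tau\colon\sigma^*X\to X$ is surjective outside $\theta$. So if a point $x\ne\theta$ lies in the support of $X$, then so does $x^{(-1)}$. If $\theta$ were in the support of $\sigma^*X$, all $\theta^{(i)}$ with $i<0$ would lie in the support of $X$. This is impossible, and the claim follows. Since $A_S$ acts on the fiber at $\theta$ through scalars, we conclude that $\sigma^*N_1$ maps onto $\sigma^*N_3|_\theta$.

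Now let $\rho$ be an $\bar L$-linear form on $\sigma^*N|_\theta$ which annihilates $(\sigma^*y)(\theta)$. Put $\vartheta=s(\theta)$ and view $\rho$ as a form on $\sigma^*N/(s-\vartheta)$. In an $\bar L[s]$-basis of $N$, the matrix $\Theta$ of $\tau$ and the column $\psi=\sigma(y)$ satisfy the hypotheses of Theorem 7.1. So $\rho$ lifts to an $\bar L[s]$-linear form on $\sigma^*N$ which annihilates $\sigma^*y$. Because $\bar L$ is perfect, this form vanishes on $\sigma^*N_1$. Hence $\rho$ vanishes on $\sigma^*N_3|_\theta$.

Conversely, every form that vanishes on $\sigma^*N_3|_\theta$ annihilates $(\sigma^*y)(\theta)$. So the first dimension is also $\operatorname{rk}N_3$. ∎

Write $B=B(M)$. Let $E(\Psi_M)$ be the field generated over $E$ by the entries of $\Psi_M$ with respect to $E$-bases.

**Lemma 7.3.** $\operatorname{trdeg}_LL(\Pi_M)=\operatorname{trdeg}_EE(\Psi_M)$.

*Proof.* For $m\geq0$ apply Lemma 7.2 to
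$$N=\bigoplus_{j=0}^m(B^\vee\otimes M)^{\otimes j},\qquad y=(\Psi_M^{\otimes j})_{j}.$$
The coordinates of $y$ are the monomials of degree at most $m$ in the entries of $\Psi_M$. Those of $(\sigma^*y)(\theta)$ are the monomials of degree at most $m$ in the entries of $\Pi_M$. So the filtered algebras $\bar L(C)[\Psi_M]$ and $\bar L[\Pi_M]$ have the same Hilbert function, and hence the same dimension. Algebraic extensions of the ground fields do not change the transcendence degrees. ∎

**Lemma 7.4.** *Let $V$ and $W$ be $\tau$-modules over $E$. Let $Y\colon W\to V$ be a $\tau$-equivariant isomorphism over an extension field of $E$ to which $\sigma$ has been extended. Then the Zariski closure of $Y$ in the $E$-scheme $\operatorname{Isom}(W,V)$ is stable under $G_{V\oplus W}$.*

*Proof.* The coordinate ring $\operatorname{Sym}(V^\vee\otimes W)[\det^{-1}]$ is a union of objects of $\langle V\oplus W\rangle$. Evaluation at $Y$ intertwines $\tau$ with $\sigma$. So its kernel is a union of subobjects and is stable under $G_{V\oplus W}$. ∎

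**Lemma 7.5.** *Let $H$ be the kernel of $G_M\to G_M^{\rm lim}$. Then $\operatorname{trdeg}_EE(\Psi_M)=\dim H$.*

*Proof.* Let $Z$ be the Zariski closure of $\Psi_M$ in $\operatorname{Isom}(B_E,M_E)$. We must show that $\dim Z=\dim H$.

By Theorem 4.2, the functor $N\mapsto B(N)_E$ gives a second fiber functor on $\langle M\rangle$ over $E$. Its isomorphisms with the forgetful functor form a $G_M$-torsor, which is closed in $\operatorname{Isom}(B_E,M_E)$, and $\Psi$ is an $\mathcal E$-valued point of it. For $N\in\langle M\rangle\cap\mathcal L$ the isomorphism $\Psi_N$ is defined over $E$, by Corollary 3.4. So the image of $\Psi$ in the corresponding $G_M^{\rm lim}$-torsor is an $E$-rational point. The fiber over this point is an $H$-torsor and contains $Z$. Thus $\dim Z\le\dim H$.

By Lemma 7.4, $Z$ is stable under $G_{M\oplus B}$. By Lemma A.2, the kernel of $G_{M\oplus B}\to G_B$ is the subgroup of $G_M$ which acts trivially on $\langle M\rangle\cap\langle B_E\rangle$. Since $\langle B_E\rangle\subset\mathcal L$, this subgroup contains $H$. So $Z$ is stable under left multiplication by $H$. This action is free, and therefore $\dim Z\geq\dim H$. ∎

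**Lemma 7.6.** *If $M$ is mixed, then $G_M^{\rm lim}$ is finite.*

*Proof.* Let $N$ be a tensor generator of $\langle M\rangle\cap\mathcal L$. After a constant change of basis, $N$ has a block triangular matrix $\Phi$ over $R$ whose diagonal blocks define simple $\tau$-modules over $\breve Q$. Let $N_0$ be one of these. We first show that $N_0$ is trivial.

By Lemma 3.3, its base change to $E$ is a simple object of $\langle M\rangle$. So it is a subquotient of a tensor product of composition factors of $M_E$ and their duals. Therefore $N_0$ has a single weight at $\infty$ and only the weight $0$ elsewhere. The determinant of its matrix lies in $k(C)^\times$ and has a divisor of degree zero. Hence the weight at $\infty$ is $0$ as well.

So $N_0$ has, at every closed point of $C$, a lattice on which $\tau$ is an isomorphism. At almost all points we can take the lattice spanned by the given basis. These lattices define a vector bundle $\mathcal N$ on $C_k$ with $\sigma^*\mathcal N\cong\mathcal N$. Since $C$ is projective, such a pair descends to a vector bundle on $C$ [Dr, Proposition 1.1]. Thus $N_0$ is trivial.

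We may therefore assume that $\Phi$ is unipotent and upper triangular, with entries in $R\subset L\otimes Q$. The map $1-\sigma$ is surjective on $\bar L\otimes Q$. So we can solve $Y=\Phi\,\sigma(Y)$ successively by a unipotent matrix $Y$ over $\bar L\otimes Q$. The Zariski closure of $Y$ over $E$ is finite. By Lemma 7.4 the group $G_N=G_M^{\rm lim}$ acts on it, and the action is free. Hence $G_M^{\rm lim}$ is finite. ∎

*Proof of the Period Theorem 6.1.* The formula follows from Lemmas 7.3 and 7.5. The assertion about mixed motives is Lemma 7.6. ∎

## A. Background on Tannakian Categories

By Proposition 2.1 our categories need not be neutral. We collect the facts used above; see [De] and [DM]. Tannakian subcategories are understood to be full and closed under subquotients.

**A.1.** Let $\mathcal T$ be a Tannakian category over $Q$ with a tensor generator $V$. Let $\omega$ be a fiber functor over a field and $G=\operatorname{Aut}^\otimes(\omega)$.

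1. The group $G$ is the subgroup scheme of $\mathrm{GL}(\omega V)$ which stabilizes all subobjects of tensor constructions on $V$.
2. For a second fiber functor $\omega'$ over the same field, $\operatorname{Isom}^\otimes(\omega',\omega)$ is a $G$-torsor and a closed subscheme of $\operatorname{Isom}(\omega'V,\omega V)$.
3. A Tannakian subcategory $\mathcal T'$ again has a tensor generator. The map from $G$ to its group is faithfully flat, and an object belongs to $\mathcal T'$ if and only if the kernel acts trivially on it.
4. For a suitable finite extension $Q'/Q$, the category $\mathcal T_{Q'}$ of objects of $\mathcal T$ with a $Q'$-action is neutral. Passing to $\mathcal T_{Q'}$ changes $G$ only by extension of scalars.

**Lemma A.2.** *Let $V$ and $W$ be objects of a Tannakian category over $Q$. The projection $G_{V\oplus W}\to G_V$ identifies the kernel of $G_{V\oplus W}\to G_W$ with the subgroup of $G_V$ that acts trivially on $\langle V\rangle\cap\langle W\rangle$.*

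*Proof.* An object with $Q'$-action lies in $\langle V\rangle_{Q'}$ if and only if the underlying object lies in $\langle V\rangle$, and likewise for $W$. So the intersection commutes with extension of scalars. By A.1 we may thus assume that the category is neutral and that the fiber functor is defined over its field of coefficients.

The kernel $H'$ of $G_{V\oplus W}\to G_W$ embeds into $G_V$. Its image is normal, because $G_{V\oplus W}\to G_V$ is faithfully flat. By A.1(3), the representations of $G_V/H'$ are exactly the objects of $\langle V\rangle$ which lie in $\langle W\rangle$. Their common kernel is $H'$. ∎
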